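\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\def\E{\mathsf{E}}
\def\P{\mathsf{P}}
\def\R{\mathbb{R}}
\def\cG{\mathcal{G}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\one{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[The additivity principle for open exclusion]{The additivity principle for the weakly asymmetric exclusion process with open boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Staircase tableaux describe the steady state of the exclusion process with open boundaries, but not the fluctuations of its current. For weak asymmetry, the additivity principle of Bodineau and Derrida predicts that the cost of an atypical current is found by optimizing over density profiles that do not depend on time. On a ring this prediction is false. We prove that with open boundaries it is true for every strength of the drift, all positive boundary rates and every value of the current. As a consequence we establish a dynamical phase transition predicted by Baek, Kafri and Lecomte.
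\end{abstract}

\vspace{.5cm}
\noindent{\em Key words and phrases:} exclusion process, additivity principle, current large deviations, Markov duality, dynamical phase transition.
\vspace{.5cm}

\section{Introduction}

Corteel and Williams \cite{cw} introduced staircase tableaux in order to describe the steady state of the asymmetric exclusion process (ASEP) on $N$ sites, with hopping rates $1,q$ and boundary rates $\alpha,\beta,\gamma,\delta$. Dasse--Hartaut and Hitczenko \cite{dh} found the limit laws for the Greek letters in a uniformly chosen tableau, which corresponds to $q=1$ and four equal boundary rates; see \cite{hj} for a weighted version. A tableau describes the process at one instant. It gives the mean current, but not the law of the number of particles that cross the system in a long time. We study that law when $q=e^{-\nu/N}$, the scale at which drift and diffusion compete.

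Bodineau and Derrida \cite{bd04,bd06} proposed an answer, known as the \emph{additivity principle}. The probability of an average current $J/N$ over a long time $t$ should be about $\exp(-tU(J)/N)$, where
\begin{equation}\label{eq:U}
U(J)=\inf_\rho I(J,\rho),\qquad I(J,\rho)=\int_0^1\frac{(J+\rho'-\nu\sigma(\rho))^2}{4\sigma(\rho)}\,dx,\qquad \sigma(y)=y(1-y),
\end{equation}
and $\rho$ ranges over density profiles joining the densities of the two reservoirs. The hypothesis behind \eqref{eq:U} is that the cheapest way to produce the current uses one profile, held fixed in time.

Bertini, De Sole, Gabrielli, Jona-Lasinio and Landim \cite{bdgjl} showed that in general one must optimize over time-dependent profiles. They gave a sufficient condition for \eqref{eq:U} which covers the symmetric process $\nu=0$; see also \cite{ddr}. With a drift the hypothesis can fail: on a ring, travelling waves do better than any fixed profile \cite{bd05}, see also \cite{bgl}. For the open system with a drift, \eqref{eq:U} has been used as an assumption \cite{bd06}, tested against small time-dependent perturbations and numerically \cite{sa,sda}, and used to predict phase transitions \cite{bkl}. As far as we know it has not been proved. The recent paper \cite{bd26} notes that precise conditions for the reduction to fixed profiles have not been derived.

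We prove the additivity principle for this process with no restriction on $\nu$, on the reservoir densities, or on $J$. The results are stated in Section~\ref{sec:main}. Theorem~\ref{thm:cgf} identifies the limit of the cumulant generating function of the current. Theorem~\ref{thm:ldp} shows that $U$ is strictly convex and is the rate function, so that not even a convex envelope is needed. Corollary~\ref{cor:dpt} gives the phase transition. The proofs start from the particle system and use no hydrodynamic limit theorem.

The main difficulty is a range of biases in which the current is reduced by the conditioning and the natural variational problem loses its concavity. The phase transition lies in this range. There we pass to a dual exclusion process which is \emph{reversible}, so that its principal eigenvalue is given by a problem without a time variable. A second duality, between two nonconvex variational problems, leads back to \eqref{eq:U}.

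\section{Definitions and notation}

Fix $\alpha,\beta,\gamma,\delta>0$ and $\nu\ge0$, and put $q=e^{-\nu/N}$. A configuration is a word $\tau\in\{0,1\}^N$. In continuous time, particles jump to an empty neighbouring site at rate $1$ to the right and $q$ to the left. They enter and leave at site $1$ at rates $\alpha$ and $\gamma$, and they leave and enter at site $N$ at rates $\beta$ and $\delta$. The reservoir densities are
\[
\rho_-=\frac{\alpha}{\alpha+\gamma},\qquad \rho_+=\frac{\delta}{\beta+\delta}.
\]

Bond $x\in\{0,\dots,N\}$ joins $x$ and $x+1$, where $0$ and $N+1$ stand for the reservoirs. Let $R_x$ and $L_x$ be the sets of configurations in which a jump across bond $x$ to the right, respectively to the left, is possible. The rates of these jumps are denoted by $c_x^+$ and $c_x^-$. Thus $(c_x^+,c_x^-)$ is $(\alpha,\gamma)$ for $x=0$, it is $(\beta,\delta)$ for $x=N$, and it is $(1,q)$ for the \emph{bulk} bonds $0<x<N$. For $\tau\in R_x$ we write $\tau^x\in L_x$ for the result of the jump. In the bulk,
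\begin{equation}\label{eq:grad}
\one_{L_x}-\one_{R_x}=\tau_{x+1}-\tau_x .
\end{equation}

A \emph{height function} is a map $h:\{0,\dots,N\}\to\mathbb Z$ with $h(x-1)-h(x)=\tau_x$. A jump across bond $x$ raises $h(x)$ by one if it goes to the right and lowers it by one otherwise. Let $\cG$ be the generator of the height process. The integrated current is $Q_t=h_t(0)-h_0(0)$.

For $\mu\in\R$ we have $\cG(e^{\mu h(0)}g(\tau))=e^{\mu h(0)}(M_\mu g)(\tau)$, where $M_\mu$ is an irreducible matrix with nonnegative off-diagonal entries. Let $E_N(\mu)$ be its Perron eigenvalue, and let $v$ and $\ell$ be positive left and right eigenvectors with $\sum v=\sum v\ell=1$. Then
\[
E_N(\mu)=\lim_{t\to\infty}t^{-1}\log\E\, e^{\mu Q_t},
\]
and this function is convex. We write $\pi=v\ell$, a probability measure on configurations.

A profile is \emph{admissible} if it is a $C^1$ map $\rho:[0,1]\to(0,1)$ with $\rho(0)=\rho_-$ and $\rho(1)=\rho_+$. The infimum in \eqref{eq:U} is over such profiles, and we set
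\[
\Lambda(\mu)=\sup_{J\in\R}\{\mu J-U(J)\}.
\]
Integrals without limits are over $[0,1]$. Constants $C$ and those in $O(\cdot)$ do not depend on $N$.

\section{Preliminaries and outline of the argument}

We bound $E_N(\mu)$ from below by choosing a flow on the set of configurations, and from above by choosing a function of the height. The lower bound works in the same way for every $\mu$. For $\mu\notin(-\nu,0)$ the upper bound comes from the exponential of a linear function. For $\mu\in(-\nu,0)$ it comes from an eigenfunction of the dual process. Both upper bounds need a statement of local equilibrium. This section provides these tools.

\subsection{Bounds for the principal eigenvalue}

The two bounds below are forms of the Donsker--Varadhan principle \cite{dv}.

\begin{lemma}\label{lem:basic}
{\rm(i)} For every initial configuration, $|\log\E e^{\mu Q_t}-tE_N(\mu)|\le|\mu|N$.

{\rm(ii)} If $F$ is a positive function on height functions with $F(h+1)=e^\mu F(h)$, then $E_N(\mu)\le\E_\pi[\cG F/F]$.
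\end{lemma}

\begin{proof}
(i) Run all height functions with the same Poisson clocks. This coupling preserves the pointwise order and commutes with adding a constant. Two height functions that agree at $0$ differ by at most $N$, so their currents differ by at most $N$ at all times. It remains to note that $\sum_\tau v(\tau)\E_\tau e^{\mu Q_t}=e^{tE_N(\mu)}$.

(ii) Write $F=e^{\mu h(0)}\ell e^f$, with $f$ a function of $\tau$. Then
\[
\E_\pi[\cG F/F]=\sum_{\tau,\tau'}v(\tau)M_\mu(\tau,\tau')\ell(\tau')e^{f(\tau')-f(\tau)}.
\]
Use $e^z\ge1+z$ off the diagonal. The terms linear in $f$ cancel by the two eigenvector equations.
\end{proof}

For the lower bound we need flows without divergence. They are supplied by the telescoping that underlies the matrix ansatz \cite{dehp}, and hence staircase tableaux. Given any real function $m$ on $\{0,1\}^{N-1}$, define $\varphi_x$ on $R_x$ by
\[
\varphi_0(0Y)=m(Y),\qquad \varphi_x(X10Y)=m(X1Y)+m(X0Y),\qquad\varphi_N(X1)=m(X),
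\]
where $X$ and $Y$ are words and, in the middle formula, $X$ has length $x-1$.

\begin{lemma}\label{lem:flow}
Let $p$ be a positive probability measure on $\{0,1\}^N$. For $\tau\in R_x$ put $A=c_x^+p(\tau)$ and $B=c_x^-p(\tau^x)$. Then
\[
E_N(\mu)\ge\mu\sum_Y m(Y)-\sum_{x=0}^N\sum_{\tau\in R_x}\frac{(\varphi_x(\tau)-A+B)^2}{4\min(A,B)}.
\]
\end{lemma}

\begin{proof}
Regard $\varphi_x(\tau)$ as a flow from $\tau$ to $\tau^x$. Fix $\tau$, and let $d_x$ be $2\tau_x-1$ times the value of $m$ at the word $\tau$ with its $x$th letter deleted. The net flow into $\tau$ is $d_1$ through bond $0$, is $d_{x+1}-d_x$ through a bulk bond $x$, and is $-d_N$ through bond $N$. The total is zero.

Put $z=\log(\ell(\tau^x)/\ell(\tau))+\mu\one_{x=0}$. Averaging $M_\mu\ell/\ell=E_N(\mu)$ over $p$ gives
\[
E_N(\mu)=\sum_x\sum_{\tau\in R_x}\big[A(e^z-1)+B(e^{-z}-1)\big].
\]
Each summand is at least
\[
(A-B)z+\min(A,B)z^2\ \ge\ \varphi_x(\tau)z-\frac{(\varphi_x(\tau)-A+B)^2}{4\min(A,B)}.
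\]
Since the flow has no divergence, the terms $\varphi_x(\tau)z$ add up to $\mu\sum m$.
\end{proof}

\subsection{Local equilibrium}

For a probability measure $P$ on $\{0,1\}^N$ let
\[
\cD(P)=\sum_{x=1}^{N-1}\sum_{\tau\in R_x}\Big(\sqrt{P(\tau)}-\sqrt{P(\tau^x)}\Big)^2.
\]
The empirical measure of $\tau$ has mass $\tau_x/N$ at $x/N$. The next lemma is a version of the usual replacement and energy estimates \cite[Chapter~5]{kl}. We prove the form that we need.

\begin{lemma}\label{lem:loc}
Suppose that $N\cD(P_N)$ is bounded. Every subsequence has a further subsequence along which the empirical measure converges in law to $r(x)\,dx$, where $r:[0,1]\to[0,1]$ is a random continuous function, and the following hold.
\begin{itemize}
\item[(a)] If $x_N/N\to x\in[0,1]$, then $P_N(\tau_{x_N}=1)\to\E r(x)$. If the $x_N$ are bulk bonds, then $P_N(R_{x_N})$ and $P_N(L_{x_N})$ tend to $\E\sigma(r(x))$.
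\item[(b)] The function $w=\arcsin\sqrt r$ is almost surely in $H^1$, and $\E\int w'^2\le\liminf N\cD(P_N)$.
\end{itemize}
\end{lemma}

\begin{proof}
By compactness we may assume convergence to a limit with a measurable density $0\le r\le1$. Call $\chi$ a cylinder function if it is a smooth function of finitely many integrals of smooth functions against the empirical measure. Exchanging two sites changes $\chi$ by $O(N^{-1})$, and by $O(N^{-2})$ if the sites are adjacent.

The transposition of $x$ and $y$ is a product of adjacent transpositions in which each bond between $x$ and $y$ occurs at most twice. By the triangle and Cauchy--Schwarz inequalities it moves $\sqrt{P_N}$ by at most $2(2|x-y|\cD(P_N))^{1/2}$ in $\ell^2$. So for $|x-y|\le\varepsilon N$ it moves $P_N$ by $O(\sqrt\varepsilon)$ in total variation. Let $\bar\tau$ be the average of $\tau$ over an interval of $\lfloor\varepsilon N\rfloor$ sites containing $x$ and $x+1$. Averaging over the positions to which these two sites can be moved, we get
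\begin{equation}\label{eq:repl}
\E[\chi\tau_x]=\E[\chi\bar\tau]+O(\sqrt\varepsilon)+o(1),\qquad
\E[\chi\one_{R_x}]=\E[\chi\sigma(\bar\tau)]+O(\sqrt\varepsilon)+o(1),
\end{equation}
uniformly in $x$, and the same for $L_x$.

Let $H(x)=\sum_{i\le k}\chi_iH_i(x)$, with cylinder functions $\chi_i$ and $H_i\in C_c^\infty(0,1)$. Apply $(\sqrt a-\sqrt b)^2\ge a(1-e^g)+b(1-e^{-g})$ with $g=H(x/N)/N$. By \eqref{eq:grad},
\[
N\cD(P_N)\ge\E\sum_x\Big[H(x/N)(\tau_{x+1}-\tau_x)-\frac{H(x/N)^2}{2N}(\one_{R_x}+\one_{L_x})\Big]-O(N^{-1}).
\]
Sum by parts, use \eqref{eq:repl}, and let $N\to\infty$ and then $\varepsilon\to0$. This gives
\[
\liminf N\cD(P_N)\ge\E\Big[-\int H'r-\int H^2\sigma(r)\Big].
\]
Cylinder functions are dense in $L^2$ of the law of $r$, so the $\chi_i$ may be replaced by the indicators of a measurable partition. Let the $H_i$ exhaust a countable dense family containing $0$. By monotone convergence, the lower limit is at least $\E S$, where $S$ is the supremum of the bracket over all $H\in C_c^\infty(0,1)$.

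If $S<\infty$, the Riesz representation theorem in $L^2(\sigma(r)dx)$ shows that $r\in H^1$ and $S=\int r'^2/(4\sigma(r))$, with $0/0=0$. The functions $\arcsin\sqrt{\varepsilon+(1-2\varepsilon)r}$ then have Dirichlet integral at most $S$, which proves (b). Since $r$ is continuous, (a) follows from \eqref{eq:repl} with $\chi=1$.
\end{proof}

\section{The stationary variational problem and some consequences}

Write $\rho=\frac12(1+\sin u)$ with $|u|<\pi/2$, so that $\sigma=\sigma(\rho)=\frac14\cos^2u$ and $\rho'^2=\sigma u'^2$. Expanding the square in \eqref{eq:U} gives
\begin{equation}\label{eq:red}
\mu J-I(J,\rho)=\omega J-\frac14\int\Big(u'^2+\frac{J^2}{\sigma}+\nu^2\sigma\Big)+\frac\nu2(\rho_+-\rho_-),
\end{equation}
where
\[
\omega=\mu+\frac\nu2+\frac12\log\frac{\rho_-(1-\rho_+)}{\rho_+(1-\rho_-)}.
\]
We maximize the right side of \eqref{eq:red} over $J\in\R$ and all $u\in H^1$ with $|u|\le\pi/2$ and the given boundary values, with $0/0=0$.

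\begin{lemma}\label{lem:static}
Every maximizing sequence has a subsequence along which $J$ converges to the current of a maximizer. For every maximizer, $\rho$ is smooth and admissible, so the maximum is $\Lambda(\mu)$. There is a smooth function $\lambda$ with
\begin{equation}\label{eq:EL1}
\rho'=-J+(\nu+2\lambda)\sigma(\rho),\qquad\int\lambda=\mu,
\end{equation}
and
\begin{equation}\label{eq:EL2}
\lambda'=\lambda(\lambda+\nu)(2\rho-1).
\end{equation}
If $\mu\in(-\nu,0)$ then $-\nu<\lambda<0$ everywhere. Otherwise $\lambda(\lambda+\nu)\ge0$ everywhere.
\end{lemma}

\begin{proof}
Since $J^2/\sigma\ge4J^2$, maximizing sequences are bounded in $\R\times H^1$. Weak lower semicontinuity and Fatou's lemma give the first claim.

Suppose that a maximizer has $|u(x_0)|=\pi/2$. Then $\sigma\le C|x-x_0|$, so finiteness of the integral forces $J=0$. In that case reflection in $\pm\pi/2$ shows that $u$ minimizes $\int(u'^2+\nu^2\sigma)$ among all real functions with its boundary values. So it is a smooth solution of a pendulum equation, and $u'(x_0)=0$. As $\pm\pi/2$ are equilibria, $u$ is constant, which contradicts the boundary values. Hence $|u|<\pi/2$, and $u$ is smooth by the Euler--Lagrange equation.

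Define $\lambda$ by the first equation in \eqref{eq:EL1}. Variation of $J$ gives $\int\lambda=\mu$, and variation of $\rho$ gives \eqref{eq:EL2}. A solution of \eqref{eq:EL2} that takes the value $0$ or $-\nu$ is constant, which proves the last claims.
\end{proof}

For $\lambda\in C^1$ and a bounded function $y$ put
\[
\cH(y,\lambda)=\lambda(0)\rho_--\lambda(1)\rho_++\int\big[\lambda'y+\lambda(\lambda+\nu)\sigma(y)\big].
\]

\begin{corollary}\label{cor:H}
{\rm(i)} If $\rho$ is admissible, $(J,\rho,\lambda)$ satisfies \eqref{eq:EL1}, and $\tilde\lambda\in C^1$ has integral $\mu$, then
\[
\cH(\rho,\tilde\lambda)=\mu J-I(J,\rho)+\int(\tilde\lambda-\lambda)^2\sigma(\rho).
\]

{\rm(ii)} If $\mu\notin(-\nu,0)$ and $\lambda$ comes from a maximizer, then $\cH(y,\lambda)\le\Lambda(\mu)$ for all $y$.
\end{corollary}

\begin{proof}
Integration by parts and \eqref{eq:EL1} give $\cH(\rho,\tilde\lambda)=\int[\tilde\lambda(J-2\lambda\sigma)+\tilde\lambda^2\sigma]$, while $I(J,\rho)=\int\lambda^2\sigma$. This proves (i). In (ii), the integrand of $\cH$ is concave in $y$, and by \eqref{eq:EL2} it is stationary at $y=\rho$. So $\cH(y,\lambda)\le\cH(\rho,\lambda)=\Lambda(\mu)$.
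\end{proof}

\section{Main results}\label{sec:main}

Both theorems hold for all $\alpha,\beta,\gamma,\delta>0$ and all $\nu\ge0$. The first concerns the cumulant generating function of the current.

\begin{theorem}\label{thm:cgf}
For every $\mu\in\R$,
\[
\lim_{N\to\infty}\ \lim_{t\to\infty}\ \frac Nt\log\E e^{\mu Q_t}=\max_{J,\rho}\Big\{\mu J-\int_0^1\frac{(J+\rho'-\nu\rho(1-\rho))^2}{4\rho(1-\rho)}\,dx\Big\},
\]
where $J$ ranges over $\R$ and $\rho$ over admissible profiles.
\end{theorem}

The second is the additivity principle in its original form. It holds on every time scale longer than the diffusive one.

\begin{theorem}\label{thm:ldp}
The function $\Lambda$ is differentiable and $U$ is strictly convex. Let $t_N/N^2\to\infty$. Then, for arbitrary initial configurations, $NQ_{t_N}/t_N$ satisfies the large deviation principle with speed $t_N/N$ and rate function $U$. In particular, for $J_1<J_2$,
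\[
\lim_{N\to\infty}\frac N{t_N}\log\P\Big(J_1\le\frac{NQ_{t_N}}{t_N}\le J_2\Big)=-\min_{J_1\le J\le J_2}U(J).
\]
\end{theorem}

When the four boundary rates are equal, as for the uniform tableaux of \cite{dh}, a strong enough drift produces the singularity predicted in \cite{bkl}.

\begin{corollary}\label{cor:dpt}
Let $\rho_-=\rho_+=1/2$. The rate function of the current equals $(J-\nu/4)^2$ if $16J^2\ge\nu^2-4\pi^2$, and is strictly smaller otherwise. For $\nu>2\pi$ it is therefore not analytic at $J=\pm\frac14\sqrt{\nu^2-4\pi^2}$.
\end{corollary}

\noindent{\bf Remark:} In the range $16J^2<\nu^2-4\pi^2$ the flat profile stops being optimal, as it does on a ring. On a ring the profile that replaces it may move. Here Theorem~\ref{thm:ldp} shows that a profile at rest always achieves the optimal cost.

\section{Proofs}

\subsection{Proof of Theorem~\ref{thm:cgf}}
We must show that $NE_N(\mu)\to\Lambda(\mu)$. We prove the lower bound first and deduce from it that $\pi$ is in local equilibrium. We then prove the upper bound in each of the two ranges of $\mu$. For the upper bounds we pass to a subsequence along which $NE_N(\mu)$ tends to its upper limit.

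\subsubsection{The lower bound}
Fix $J$ and a smooth admissible $\rho$, and put $\rho_x=\rho(x/N)$. In Lemma~\ref{lem:flow} let $p$ be the product measure with densities $\rho_1,\dots,\rho_N$. Let $m$ be $J/N$ times the product measure with densities $\rho_1,\dots,\rho_{N-1}$. For a bulk bond $x$ and $\tau=X10Y$ we have
\[
A=\rho_x(1-\rho_{x+1})\,p_x(XY),\qquad B=q(1-\rho_x)\rho_{x+1}\,p_x(XY),\qquad\varphi_x(\tau)=\frac JN\,\tilde p_x(XY).
\]
Here $p_x$ and $\tilde p_x$ are product probability measures on $N-2$ sites whose densities differ by $O(N^{-1})$ at each site. Hence $\sum\tilde p_x^2/p_x=1+O(N^{-1})$. Moreover,
\[
A-B=\frac{p_x(XY)}N\big(-\rho'+\nu\sigma(\rho)+O(N^{-1})\big),
\]
with $\rho$ evaluated at $x/N$. So bond $x$ contributes
\[
\frac1{N^2}\frac{(J+\rho'-\nu\sigma(\rho))^2}{4\sigma(\rho)}+O(N^{-3})
\]
to the sum in the lemma. Since $\alpha(1-\rho_-)=\gamma\rho_-$ and $\beta\rho_+=\delta(1-\rho_+)$, the same computation shows that each boundary bond contributes $O(N^{-2})$. Therefore
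\begin{equation}\label{eq:lower}
NE_N(\mu)\ge\mu J-I(J,\rho)-O(N^{-1}),
\end{equation}
with an error that does not depend on $\mu$. By Lemma~\ref{lem:static}, $\liminf NE_N(\mu)\ge\Lambda(\mu)$.

\subsubsection{Estimates for $\pi$}
Apply Lemma~\ref{lem:basic}(ii) to $F=\sqrt{\pi(\tau)}\exp(\sum_x\mu_xh(x))$. We take $\mu_0=\frac12\log(\gamma/\alpha)$ and $\mu_N=\frac12\log(\delta/\beta)$, and in the bulk a common value $\eta=O(N^{-1})$ chosen so that $\sum\mu_x=\mu$. The contribution of bond $x$ to $\E_\pi[\cG F/F]$ is
\[
\sum_{\tau\in R_x}\Big[(c_x^+e^{\mu_x}+c_x^-e^{-\mu_x})\sqrt{\pi(\tau)\pi(\tau^x)}-c_x^+\pi(\tau)-c_x^-\pi(\tau^x)\Big].
\]
At a boundary bond the summand is $-\big(\sqrt{c_x^+\pi(\tau)}-\sqrt{c_x^-\pi(\tau^x)}\big)^2$. Put $c=\frac12(e^\eta+qe^{-\eta})=\frac{1+q}2+O(N^{-2})$. The bulk bonds together give
\[
-c\,\cD(\pi)+\frac{1-q}2\sum_{x=1}^{N-1}\big(\pi(L_x)-\pi(R_x)\big)+O(N^{-1})=-c\,\cD(\pi)+O(N^{-1}),
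\]
by \eqref{eq:grad}. We compare this with \eqref{eq:lower} and use the Cauchy--Schwarz inequality at the boundaries. Uniformly for $\mu$ in a compact set,
\begin{equation}\label{eq:apriori}
|NE_N(\mu)|\le C,\qquad N\cD(\pi)\le C,\qquad
\sum_{\tau\in R_x}|c_x^+\pi(\tau)-c_x^-\pi(\tau^x)|\le\frac C{\sqrt N}\quad(x=0,N).
\end{equation}
In particular $\pi(\tau_1=1)\to\rho_-$ and $\pi(\tau_N=1)\to\rho_+$. Also, the convex functions $NE_N$ are Lipschitz on compact sets, uniformly in $N$.

\subsubsection{The upper bound for $\mu\notin(-\nu,0)$}
Let $\lambda$ come from a maximizer in Lemma~\ref{lem:static}. Take $F=\exp(\sum_x\mu_xh(x))$, where now $\mu_x$ is the integral of $\lambda$ over $[\frac x{N+1},\frac{x+1}{N+1}]$. By \eqref{eq:apriori} each boundary bond contributes $O(N^{-3/2})$ to $\E_\pi[\cG F/F]$. A bulk bond contributes the mean of
\begin{multline*}
(e^{\mu_x}-1)\one_{R_x}+q(e^{-\mu_x}-1)\one_{L_x}\\
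=\mu_x(\tau_x-\tau_{x+1})+(1-q)\mu_x\one_{L_x}+\frac{\mu_x^2}2(\one_{R_x}+\one_{L_x})+O(N^{-3}).
\end{multline*}
Sum the first term by parts and apply Lemma~\ref{lem:loc}(a) to $\pi$. Along a further subsequence, $N\E_\pi[\cG F/F]\to\E\cH(r,\lambda)$. By Lemma~\ref{lem:basic}(ii) and Corollary~\ref{cor:H}(ii), $\limsup NE_N(\mu)\le\Lambda(\mu)$.

\subsubsection{The dual process}
It remains to treat $\mu=-\nu\theta$ with $\nu>0$ and $0<\theta<1$. Put $n=\lfloor\theta N\rfloor$. By the uniform Lipschitz property it suffices to bound $NE_N(n\log q)$. From now on $\pi$ refers to this value of the bias.

Let $\hat\cG$ be the generator with the same bulk rates and the boundary rates
\[
\hat\alpha=\rho_-,\qquad\hat\gamma=q(1-\rho_-),\qquad\hat\beta=1-\rho_+,\qquad\hat\delta=q\rho_+.
\]
We use the duality of this process that goes back to G\"artner \cite{g} and Sch\"utz \cite{s}; for open boundaries see Barraquand and Corwin \cite{bc}. Here is the derivation. Put $Z_x=q^{h(x)}$. Checking the local configurations gives
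\begin{align*}
\hat\cG Z_x&=(Z_{x-1}-Z_x)+q(Z_{x+1}-Z_x)\qquad(0<x<N),\\
\hat\cG Z_0&=q(Z_1-Z_0)-(1-q)\rho_-Z_0,\\
\hat\cG Z_N&=(Z_{N-1}-Z_N)+(1-q)\rho_+Z_N.
\end{align*}
For $\zeta\in\{0,1\}^{\{0,\dots,N\}}$ with $n$ particles let $F_\zeta=\prod_xZ_x^{\zeta_x}$. A jump changes only one of the $Z_x$, so $\hat\cG$ acts on this product by the Leibniz rule. If $\zeta_x=\zeta_{x+1}=1$, the two terms in which one particle moves onto the other add up to a multiple of
\[
q(Z_{x+1}-Z_x)Z_{x+1}+(Z_x-Z_{x+1})Z_x=(Z_x-Z_{x+1})(Z_x-qZ_{x+1})=0.
\]
Hence $\hat\cG F_\zeta=\sum_{\zeta'}K(\zeta,\zeta')F_{\zeta'}$. The matrix $K$ is the generator of an exclusion process on $\{0,\dots,N\}$ with closed ends, rate $1$ to the left and rate $q$ to the right, plus the diagonal term $(1-q)(\rho_+\zeta_N-\rho_-\zeta_0)$.

Let $\kappa_N$ be the Perron eigenvalue of $K$, let $\psi$ be a positive left eigenvector, and put $F=\sum_\zeta\psi(\zeta)F_\zeta$. Then $\hat\cG F=\kappa_NF$ and $F(h+1)=q^nF(h)$. Raising one value of $h$ multiplies $F$ by a factor in $[q,1]$.

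We now return to the original boundary rates. Let $b(Y)\in[q,1]$ be the factor by which $F$ changes in the jump $0Y\to1Y$. The contribution of bond $0$ to $\E_\pi[(\cG-\hat\cG)F/F]$ is
\[
\sum_Y(b(Y)-1)\big[(\alpha-\hat\alpha)\pi(0Y)-(\gamma-\hat\gamma)\pi(1Y)\big]+O(N^{-2}).
\]
We have $b(Y)-1=O(N^{-1})$ and $\hat\gamma/\hat\alpha=q\gamma/\alpha$, so by \eqref{eq:apriori} this is $O(N^{-3/2})$. The same holds for bond $N$. Lemma~\ref{lem:basic}(ii) now gives
\begin{equation}\label{eq:kappa}
E_N(n\log q)\le\kappa_N+O(N^{-3/2}).
\end{equation}

Conjugation by the diagonal matrix $q^{\frac12\sum x\zeta_x}$ makes $K$ symmetric, with nonzero off-diagonal entries equal to $\sqrt q$. Write the positive unit eigenvector of the symmetric matrix as $\sqrt{P_N}$. We use $\cD$, $R_x$ and $L_x$ for the $N$ bonds of the dual system as well. Evaluating the quadratic form and using \eqref{eq:grad}, we get
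\begin{multline*}
\kappa_N=-\sqrt q\,\cD(P_N)-\frac{(1-\sqrt q)^2}2\sum_{x=0}^{N-1}\big(P_N(R_x)+P_N(L_x)\big)\\
+(1-q)\big[(\rho_+-\tfrac12)P_N(\zeta_N=1)-(\rho_--\tfrac12)P_N(\zeta_0=1)\big].
\end{multline*}
By \eqref{eq:apriori} and \eqref{eq:kappa}, $N\cD(P_N)$ is bounded. Lemma~\ref{lem:loc} applies, and its limit $r=\sin^2w$ has integral $\theta$. Therefore
\begin{equation}\label{eq:dualbound}
\limsup NE_N(\mu)\le\sup\Big\{\cK(w):\ w\in H^1,\ \int\sin^2w=\theta\Big\},
\end{equation}
where, with $r=\sin^2w$,
\[
\cK(w)=-\int\Big(w'^2+\frac{\nu^2}4\sigma(r)\Big)+\nu(\rho_+-\tfrac12)r(1)-\nu(\rho_--\tfrac12)r(0).
\]

\subsubsection{From the dual problem to a stationary profile}
We show that the supremum in \eqref{eq:dualbound} is at most $\Lambda(\mu)$. The argument is in the spirit of Toland's duality \cite{t}.

Reflection in $0$ and $\pi/2$ changes neither $\cK$ nor the constraint. So the direct method gives a maximizer with values in $[0,\pi/2]$. The constraint is nondegenerate there, because $w$ is continuous and $0<\theta<1$. Thus $w$ is smooth, and for some Lagrange multiplier, which we write as $-\nu J$,
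\[
2w''=\Big(\frac{\nu^2}4\cos2w-\nu J\Big)\sin2w.
\]
The natural boundary conditions are
\[
2w'(0)=\nu(\rho_--\tfrac12)\sin2w(0),\qquad2w'(1)=\nu(\rho_+-\tfrac12)\sin2w(1).
\]
If $w$ took the value $0$ or $\pi/2$ at some point of $[0,1]$, then $w'$ would vanish there and $w$ would be constant. This is impossible, since $0<\theta<1$. We may therefore define
\[
\lambda=-\nu r,\qquad\rho=\frac12+\frac{2w'}{\nu\sin2w}=\frac12+\frac{r'}{2\nu\sigma(r)}.
\]
The boundary conditions say that $\rho(0)=\rho_-$ and $\rho(1)=\rho_+$. The differential equation gives
\[
\rho'=-J+\frac\nu4\cos2w-\nu(\rho-\tfrac12)^2\cos2w=-J+(\nu+2\lambda)\sigma(\rho).
\]
Since $\int\lambda=\mu$, this is \eqref{eq:EL1}.

At a point where $\rho\in\{0,1\}$ we have $\rho'=-J$. If $J\ne0$, each of the levels $0$ and $1$ can thus be crossed in only one direction. As $\rho$ starts and ends in $(0,1)$, it reaches neither. If $J=0$, the same conclusion follows from uniqueness for the differential equation. So $\rho$ is admissible.

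Finally, $\lambda(\lambda+\nu)=-\nu^2\sigma(r)$ and $w'^2=r'^2/(4\sigma(r))$, and substitution gives $\cH(\rho,\lambda)=\cK(w)$. By Corollary~\ref{cor:H}(i),
\[
\cK(w)=\mu J-I(J,\rho)\le\Lambda(\mu).
\]
Together with \eqref{eq:dualbound} this completes the proof of Theorem~\ref{thm:cgf}. \qed

\subsection{Proof of Theorem~\ref{thm:ldp}}
The optimal profile need not be unique. We show that the optimal current is.

\begin{proposition}\label{prop:unique}
For each $\mu$, all maximizers in Lemma~\ref{lem:static} have the same $J$.
\end{proposition}

\begin{proof}
We consider three cases.

\smallskip\noindent{\bf 1.} Suppose that $\mu\notin(-\nu,0)$, and let $(J_i,\rho_i,\lambda_i)$, $i=1,2$, come from two maximizers. By both parts of Corollary~\ref{cor:H},
\[
\Lambda(\mu)\ge\cH(\rho_2,\lambda_1)=\Lambda(\mu)+\int(\lambda_1-\lambda_2)^2\sigma(\rho_2).
\]
So $\lambda_1=\lambda_2$. The two profiles solve \eqref{eq:EL1} with the same values at both ends, and the comparison principle for ordinary differential equations gives $J_1=J_2$.

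\smallskip
For the other cases we use \eqref{eq:red}. The maps $u\mapsto-u$ and $x\mapsto1-x$ take this problem to one of the same form, with the same $\omega$ and new boundary values. The map $J\mapsto-J$ changes the sign of $\omega$. Variation of $J$ gives
\begin{equation}\label{eq:omega}
\omega=\frac J2\int\frac{dx}\sigma .
\end{equation}

\noindent{\bf 2.} Suppose that $u(0)u(1)\ge0$. We may assume that both values are nonnegative. Given two maximizers $(J_i,u_i)$, put $J=\frac12(J_1+J_2)$ and define $u\in[0,\pi/2)$ by $\sin^2u=\frac12(\sin^2u_1+\sin^2u_2)$. Then $u\in H^1$ has the right boundary values, and $\sigma=\frac12(\sigma_1+\sigma_2)$. We have
\[
u'\sin2u=\tf12\sum_iu_i'\sin2u_i,\qquad\tfrac12\sum_i\sin^22u_i\le\sin^22u,
\]
the second by concavity of $y(1-y)$. The Cauchy--Schwarz inequality gives $u'^2\le\frac12(u_1'^2+u_2'^2)$ almost everywhere. Since $J^2/\sigma$ is jointly convex, $(J,u)$ does strictly better than the two maximizers unless $J_1/\sigma_1=J_2/\sigma_2$ everywhere. At $x=0$ this says $J_1=J_2$.

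\smallskip\noindent{\bf 3.} Suppose that $u(0)u(1)<0$. If $\omega=0$ then $J=0$ by \eqref{eq:omega}. Otherwise, by the symmetries, we may assume that $\omega>0$, so that $J>0$, and that $u(0)=-a$, $u(1)=b$ with $0<a\le b$. By case 1 we may assume that the bias $\mu$ corresponding to these data lies in $(-\nu,0)$. Put $\sigma_a=\frac14\cos^2a$ and $\sigma_b=\frac14\cos^2b$.

The Euler--Lagrange equation has the first integral
\[
\rho'^2=\sigma u'^2=\nu^2\sigma^2-k\sigma+J^2
\]
for some constant $k$. There is a point with $u=0$ and $\rho'\ge0$. As $\lambda<0$, equation \eqref{eq:EL1} gives $0\le\rho'<\nu/4-J$ there, and hence $k>2\nu J$. So the quadratic has roots $0<s_1<J/\nu<s_2$, and $\sigma=1/4$ lies to the right of $J/\nu$. It follows that $\sigma\ge s_2$ throughout, and
\[
0<s_1<s_2\le\sigma_b,\qquad J=\nu\sqrt{s_1s_2}.
\]
Thus $u$ is an arc of a periodic solution. It oscillates between $\pm u_*$, where $\frac14\cos^2u_*=s_2$, and $u'$ vanishes only at these levels.

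We claim that $u$ may be assumed either to be increasing, or to have a single interior turning point, which is a maximum. Suppose that $u$ has an interior minimum. If it also has an interior maximum, choose $y<u_*$ close to $u_*$. If not, and $a<b$, choose $y\in(a,b)$. Cut out the excursion below $-y$ around the minimum, and insert its negative at a point where $u=y$. This preserves the boundary values and the value of \eqref{eq:red}, but it creates a corner, contrary to Lemma~\ref{lem:static}. In the remaining situation $a=b$, and we replace $u(x)$ by $-u(1-x)$. This proves the claim.

Along the arc, $dx=\phi(\sigma)|d\sigma|$, where
\[
\phi(s)=\frac1{\nu\sqrt{(1-4s)(s-s_1)(s-s_2)}}.
\]
The two kinds of arc therefore have lengths
\[
T_1=\int_{\sigma_a}^{1/4}\phi+\int_{\sigma_b}^{1/4}\phi,\qquad
T_2=T_1+2\int_{s_2}^{\sigma_b}\phi=2\int_{s_2}^{1/4}\phi-\int_{\sigma_b}^{\sigma_a}\phi.
\]
Both have positive derivative in $s_1$, and $\partial_{s_2}T_1>0$. Also $\partial_{s_2}T_2<0$, because
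\[
\int_{s_2}^{1/4}\phi=\frac1\nu\int_0^{\pi/2}\frac{dz}{\sqrt{s_2\cos^2z+\frac14\sin^2z-s_1}}.
\]
Fix $s_1<\sigma_b$. Let $s_2$ increase from $s_1$ to $\sigma_b$ in the first family, and then decrease back to $s_1$ in the second. The length $T$ increases strictly and continuously from $T_1(s_1,s_1)$ to infinity. So there is exactly one arc with $T=1$ if $T_1(s_1,s_1)<1$, and none otherwise. These values of $s_1$ form an interval. The arc depends continuously on $s_1$, and smoothly except at the at most one point where $s_2=\sigma_b$.

Let $\Omega$ be the right side of \eqref{eq:omega} for an arc. It is obtained from $T$ by multiplying $\phi$ by $\nu\sqrt{s_1s_2}/(2s)$. The identity
\[
\partial_{s_i}\frac{\sqrt{s_i}}{s\sqrt{s-s_i}}=\frac1{\sqrt{s_i}}\,\partial_{s_i}\frac1{\sqrt{s-s_i}}
\]
gives
\[
\partial_{s_1}\Omega=\frac\nu2\sqrt{\frac{s_2}{s_1}}\,\partial_{s_1}T,\qquad
\partial_{s_2}\Omega=\frac\nu2\sqrt{\frac{s_1}{s_2}}\,\partial_{s_2}T.
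\]
To differentiate the integrals over $[s_2,1/4]$, write them as contour integrals around that segment. Along the curve $T=1$ we obtain
\[
\frac{d\Omega}{ds_1}=\frac\nu2\Big(\sqrt{\frac{s_2}{s_1}}-\sqrt{\frac{s_1}{s_2}}\Big)\partial_{s_1}T>0.
\]
So the conditions $T=1$ and $\Omega=\omega$ determine $s_1$ and $s_2$, and hence $J$.
\end{proof}

We can now prove the theorem. The function $\Lambda$ is finite and convex, and the optimal current $J(\mu)$ is a subgradient at $\mu$. If $\mu_k\to\mu$, then maximizers for $\mu_k$ form a maximizing sequence for $\mu$. By Lemma~\ref{lem:static} and Proposition~\ref{prop:unique}, $J(\mu_k)\to J(\mu)$. Hence $\Lambda$ is continuously differentiable, with $\Lambda'(\mu)=J(\mu)$.

Since $U$ is finite everywhere, $\Lambda$ grows faster than linearly in both directions. So every real $J$ equals $J(\mu)$ for some $\mu$, and then $U(J)=\mu J-\Lambda(\mu)$. Thus $U$ is the Legendre transform of the differentiable function $\Lambda$, and it is strictly convex.

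By Lemma~\ref{lem:basic}(i) and Theorem~\ref{thm:cgf},
\[
\frac N{t_N}\log\E e^{\mu Q_{t_N}}=NE_N(\mu)+O(N^2/t_N)\longrightarrow\Lambda(\mu).
\]
The G\"artner--Ellis theorem \cite[Theorem~2.3.6]{dz} states that if such a limit is finite and differentiable on $\R$, then the large deviation principle holds with its Legendre transform as the rate function. This proves Theorem~\ref{thm:ldp}. \qed

\subsection{Proof of Corollary~\ref{cor:dpt}}
Put $y=\rho-\frac12$, so that $y(0)=y(1)=0$ and $\sigma=\frac14-y^2$. Then
\[
I(J,\rho)=\Big(J-\frac\nu4\Big)^2+\int\Big(\frac{y'^2}{4\sigma}+\frac{J^2y^2}\sigma-\frac{\nu^2y^2}4\Big).
\]
By $4\sigma\le1$ and Wirtinger's inequality, the integral is at least $(\pi^2+4J^2-\nu^2/4)\int y^2$. If this coefficient is nonnegative, then $y=0$ is optimal. If it is negative, then $y=\varepsilon\sin\pi x$ makes the integral negative for small $\varepsilon$. The corollary follows from Theorem~\ref{thm:ldp}. \qed

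\section{Conclusion and further remarks}

The large deviations of the current in the open weakly asymmetric exclusion process are given by the formula of Bodineau and Derrida for all parameters. The computations of \cite{bd06} that rest on \eqref{eq:U} are therefore statements about the particle system.

The proof also gives a second formula. For $-\nu<\mu<0$, the lower bound and the last step of the proof of Theorem~\ref{thm:cgf} show that equality holds in \eqref{eq:dualbound}. So in this range $\Lambda$ is minus the ground state energy of a classical spin chain with fixed magnetization and two boundary fields. The biases $n\log q$ at which the dual process exists are among those used in the Bethe ansatz study \cite{dge}. Under weak asymmetry they fill the interval $[-\nu,0]$ in the limit, and this is exactly where concavity fails.

Our treatment of that interval depends on the quadratic form of $\sigma$ and on the duality. We do not know whether the additivity principle, with $U$ replaced by its convex envelope, holds for every one-dimensional diffusive system between two reservoirs.

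\end{document}
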